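# Minimal Surfaces as Singularity Models of the Willmore Flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study which complete surfaces appear when the Willmore flow of a closed surface in $\mathbb R^3$ becomes singular. We prove that every complete non-flat minimal surface with finite total curvature and embedded ends is a bubble at a finite-time singularity, at scale $(T-t)|\log(T-t)|^{-4/3}$. No assumption is made on its topology, symmetry or Jacobi fields. We also show that under a nondegeneracy condition the surface is the unique smooth blowup. This applies to the Costa–Hoffman–Meeks surfaces of every genus.

## 1. Introduction

For an immersed surface $f$ in $\mathbb R^3$ with second fundamental form $A$, let
$$\mathcal W(f)=\frac12\int|A|^2\,d\mu .$$
Writing $H$ for the trace of $A$ and $A^0$ for its trace-free part, the Willmore flow is
$$\partial_tf=-(\Delta H+|A^0|^2H).\tag{1}$$

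Kuwert and Schätzle [KS1, KS2] proved that a finite-time singularity requires concentration of curvature, and that rescaling produces a complete Willmore surface. By [CFS], this surface is not compact. In [KS3] singularities were excluded for spheres with $\frac14\int|H|^2\le8\pi$, and in [LN] the possible models were listed for spheres of somewhat larger energy. In [Bl, DMSS, MBS] certain flows were shown to degenerate, without deciding whether this happens in finite time; see [MS] for numerical evidence. Li [Li] developed the flow of complete surfaces, and gave the existence and classification of singularities as the motivating problems.

These works restrict the models or force some singularity to form. We take up the converse part of the classification problem: given a complete surface, is it a model? Our main result answers this for all minimal surfaces with embedded ends, and in particular for all embedded minimal surfaces of finite total curvature.

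**Theorem 7.4.** *Let $\Sigma$ be a complete, connected, non-flat minimal surface immersed in $\mathbb R^3$, with finite total curvature and embedded ends. Then there is a Willmore flow $f$ of a closed connected immersed surface, with maximal time $T<\infty$, whose curvature blows up at exactly one point of $\mathbb R^3$. For some points $x(t)$ and some $c_*>0$, the surfaces*
$$\frac{f(\cdot,t)-x(t)}{c_*(T-t)|\log(T-t)|^{-4/3}}\tag{2}$$
*converge as $t\to T$ to the union of $\Sigma$, a catenoid and finitely many planes. The convergence is locally smooth with multiplicity one, except at finitely many points, where two sheets are joined by a catenoidal neck of size comparable to $|\log(T-t)|^{-1}$.*

Thus $\Sigma$ is a bubble in the usual sense: a component of a limit of rescalings that is smooth away from finitely many points (compare [BN, Theorem 1.5] for mean curvature flow). The additional pieces are not needed when $\Sigma$ is nondegenerate.

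**Theorem 7.5.** *Assume in addition that $\Sigma$ has a catenoidal end. Let $\mathcal G\subset O(3)$ be a finite, possibly trivial, group of symmetries of $\Sigma$ that preserves each end and fixes each limit normal. Assume that every bounded $\mathcal G$-invariant Jacobi field is the normal part of a vector in the span of the limit normals. Then the flow can be chosen on the compactification of $\Sigma$, and so that (2) converges locally smoothly to $\Sigma$ alone.*

**Corollary 7.6.** *Every Costa–Hoffman–Meeks surface and every Jorge–Meeks $k$-noid is the smooth limit of (2) for a Willmore flow of a closed surface of the same genus.*

We do not treat non-minimal Willmore surfaces or ends of higher multiplicity. Note also that in Theorem 7.4 the blowup at the smallest scale is a catenoid, and the closed surface need not be orientable.

We outline the proof. Take $T=0$ and continue each end of a small minimal surface by a sheet close to $y\,(|t|+|x|^4/64)$, which solves $u_t+\Delta^2u=0$. The heights $y|t|$ determine the fluxes of the ends, and the fluxes act on the sheets as point sources. This gives $y\sim|\log|t||^{-1/3}$ and the rate in (2).

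The normalized fluxes approach their limit only at the rate $|\log|t||^{-1}$, along a direction fixed by the geometry. A degenerate $\Sigma$ may have no deformation in that direction. We remove the obstruction by joining $\Sigma$ to a catenoid through common tangent planes. The necks then absorb the change of flux, and they close only at the singular time.

Selecting unstable modes by a topological argument is classical [BK, MZ], and was used to realize shrinkers of other flows in [St, LZ]. The logarithmic correction has the same origin as in the harmonic map flow [BHK, RS, DPW]. Our gluing uses the ideas of connected sums [Ya] and opening nodes [Tr]. Without nodes it reduces to deformation theory as in [PR].

## 2. Conventions

We use the following notation throughout.

- $X$ is the position vector, and $B_\rho$ is a ball centered at $0$. Normal fields, such as $H$ and $V=\partial_tf$, are written as functions by means of a local unit normal $\nu$. The Jacobi operator is $J=\Delta+|A|^2$.
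- Complete minimal surfaces have finite total curvature and embedded ends. The $r$ ends are graphs over planes $\nu_j^\perp$, each identified with $\mathbb R^2$. Together they form an $\mathbb R^r$-valued function $\alpha\log|x|+h+O(|x|^{-1})$, see [Sc]. Normal fields on the ends are also regarded as $\mathbb R^r$-valued.
- $Z=\operatorname{span}(\nu_j)$, $\ \nu\cdot z=(\nu_j\cdot z)_j$, and $E=\{\alpha\in\mathbb R^r:\sum\alpha_j\nu_j=0\}$. The orthogonal projection onto $E$ is $P_E$. The map $z\mapsto\nu\cdot z$ is an isomorphism from $Z$ to $E^\perp$. The flux formula gives $\alpha\in E$.
- $\mathcal G\subset O(3)$ is a finite group that preserves each end and fixes each $\nu_j$. All surfaces, normal fields and polynomials on the ends are $\mathcal G$-invariant. For Theorem 7.4, $\mathcal G$ is trivial.
- $\chi$ is a radial cutoff, equal to $1$ on $B_1$ and to $0$ outside $B_2$, and $\chi_\rho=\chi(\cdot/\rho)$.
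- The constants $C$, and those implied by $\lesssim$ and $O$, depend only on the family defined below and on the order of differentiation.

**Definition 2.1.** Let $\alpha^0\in E\setminus\{0\}$, $E'=E\cap(\alpha^0)^\perp$, $h^0\in E'$ and $\delta>0$. Consider complete connected minimal surfaces $M_{\varepsilon,v}$, defined for small $\varepsilon>0$ and for $v\in E'$ with $|v+h^0|<2\delta$. They form an *admissible family* if the following hold.

**(A1)** The ends are graphs over $\{|x|\ge\rho_0\}$ of
$$\alpha\log|x|+h+O(|x|^{-1/2}),\qquad \alpha=\alpha^0+\varepsilon v,\qquad |h-h^0|+|\partial_vh|\lesssim\varepsilon|\log\varepsilon| .$$
The expansion can be differentiated in $x$. The rest of the surface, called the *core*, has bounded area and lies in a fixed ball.

**(A2)** $|\nabla^kA|\le\varepsilon^{-C_k}$ for all $k$. The surfaces have parametrizations that are continuous in $(\varepsilon,v)$, $C^2$ in $v$, and graphical on the ends. The first two $v$-derivatives are at most $\varepsilon^{-C}$ for $h$ and in $C^2$ on the core, and at most $\varepsilon^{-C}|x|^{-1/2}$ for the remainder in (A1).

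**(A3)** If $g\in L^2$ vanishes for $|x|\ge3\rho_0$ on the ends, then $J\varphi=g$ has a solution equal to $c\log|x|+\eta+O(|x|^{-1/2})$ on the ends. Here $c$, $\eta$, the implied constant and the supremum of $|\varphi|$ on the core are at most $\varepsilon^{-C}\|g\|_2$.

For $y\in\mathbb R^r$ we write $y=y^0\alpha^0+y^\perp$ with $y^\perp\perp\alpha^0$.

## 3. General inequalities

In this section, we collect the elliptic and parabolic estimates that are later applied to the flow.

### 3.1. Elliptic inequalities

**Lemma 3.1.** *Let $\Delta\varphi=g_1+g_2$ on $\{\rho_1\le|x|\le\rho_2\}\subset\mathbb R^2$, where $\ell=\log(\rho_2/\rho_1)\ge3$. Then there are constants $c,\eta$ such that for $2\rho_1\le|x|\le\rho_2/2$,*
$$|\varphi-c\log|x|-\eta|\lesssim\ell^2\Big[\Big(\frac{\rho_1}{|x|}+\frac{|x|}{\rho_2}\Big)\big(\sup|\varphi|+\rho_2\|g_1\|_2\big)+\big\||x|g_2\big\|_2\Big].$$

*Proof.* Let $\varphi_i(x)=\frac1{2\pi}\int\log(|x-\xi|/|\xi|)\,g_i(\xi)\,d\xi$. By Cauchy–Schwarz, $|\varphi_1|\lesssim\ell^{1/2}|x|\,\|g_1\|_2$ and $|\varphi_2|\lesssim\ell^{3/2}\||x|g_2\|_2$. Now expand the harmonic function $\varphi-\varphi_1-\varphi_2$ in a Fourier series. $\square$

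Let $M=M_{\varepsilon,v}$ belong to an admissible family. Differentiating $\lambda M_{\varepsilon,v}+z$ at $\lambda=1$, $z=0$ changes the coefficient of $\log|x|$ by $c=\dot\lambda\alpha+\varepsilon\dot v$, which is an arbitrary element of $E$. We obtain Jacobi fields $\varphi_{c,z}$, for $c\in E$ and $z\in Z$, with
$$\varphi_{c,z}=c\log|x|+Sc+\nu\cdot z+O\big(\varepsilon^{-C}(|c|+|z|)|x|^{-1/2}\big),\qquad\|S\|\lesssim|\log\varepsilon|.\tag{3}$$
Here $Sc=\dot\lambda(h-\alpha)+\partial_vh\,\dot v$. Let $M^\rho$ denote $M$ with its ends cut at $|x|=\rho$.

**Lemma 3.2.** *Let $\varepsilon$ be small and $\frac12\le\varepsilon\log\rho\le2$. Every $b\in\mathbb R^r$ equals $c\log\rho+Sc+\nu\cdot z$ for a unique pair $(c,z)$, and $|c|+|z|\lesssim|b|$. Moreover, for all $\varphi$,*
$$\sup_{M^\rho}|\varphi|\le\varepsilon^{-C}\Big(\sup_{\partial M^\rho}|\varphi|+\|(1+|X|)J\varphi\|_{L^2(M^\rho)}\Big).$$

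*Proof.* For the first claim, apply $P_E$ and use $\|S\|\ll\log\rho$.

For the second, we solve the Dirichlet problem with the stated bound. We may assume that the Jacobi field $n=\nu\cdot\nu_j$ takes values in $[\frac12,1]$ on the $j$th end. There $nJ\varphi=\operatorname{div}(n^2\nabla(\varphi/n))$. In the coordinates $(\log|x|,\arg x)$ this is a uniformly elliptic equation on a cylinder of length $O(1/\varepsilon)$. The maximum principle, Poincaré's inequality and local estimates solve it with the given outer data, zero inner data and a bound $\varepsilon^{-C}$.

Cut this solution off in $\{2\rho_0\le|x|\le3\rho_0\}$ and correct the equation by (A3). Then subtract the field $\varphi_{c,z}$ that cancels the leading part of the correction at $|x|=\rho$. The equation now holds exactly, and the boundary error is at most $\varepsilon^{-C}\rho^{-1/2}\ll1$ times the size of the data. A Neumann series removes it.

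Since the Dirichlet problem is self-adjoint and always solvable, its solution is unique. $\square$

### 3.2. Parabolic inequalities

**Theorem 3.3** ([KS1, Theorem 3.5]; [KS2, Section 4], see also [Li, Section 6]). *There is $\varepsilon_0>0$ with the following property. Let a closed surface evolve by (1) on $[t',t'']$, where $t''-t'\le\rho^4$, and let $\int_{B_\rho(x)}|A|^2\le\varepsilon_0$ throughout. Assume either that $t''-t'=\rho^4$, or that $\rho^{2i}\int_{B_\rho(x)}|\nabla^iA|^2\le C_0$ at time $t'$ for $i\le k+2$. Then $|\nabla^kA|\le C(k,C_0)\rho^{-k-1}$ on $B_{\rho/2}(x)$ at time $t''$.*

We combine this with the usual interpolation inequality. On a disc of radius $\rho$, if $|\nabla^kw|\lesssim\rho^{1-k}$ for all $k$ and $|w|\le\rho d$, then
$$|\nabla^kw|\lesssim\rho^{1-k}d^{29/30}.\tag{4}$$

Let $G(x,t)$ be the fundamental solution of $\partial_t+\Delta^2$ on $\mathbb R^2$. The function $G(\cdot,1)$ is radial, analytic and rapidly decreasing. Scaling and the Fourier transform give
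$$|\nabla^kG|\lesssim(|x|+t^{1/4})^{-2-k},\qquad2\pi\Delta^3G(0,t)=-\frac1{4t^2},\qquad2\pi\Delta^2G(0,t)=\frac{\kappa_0}{t^{3/2}},\tag{5}$$
where $\kappa_0$ is a constant.

For $t'<t<0$, let $\widetilde G(x,t;\xi,t')$ be $G(x-\xi,t-t')$ minus its Taylor polynomial of degree four at $(x,t)=(0,0)$, where $t$ is given degree four. Put $\rho=|x|+|t|^{1/4}$ and $\rho'=|\xi|+|t'|^{1/4}$. Taylor's theorem gives
$$|\nabla_x^k\nabla_\xi^l\widetilde G|\lesssim\rho^{5-k}(\rho')^{-7-l}\qquad\text{if }\rho'\ge4\rho\text{ and }k\le3.\tag{6}$$

## 4. Admissible families

In this section, we construct an admissible family whose limit contains a given minimal surface.

A *configuration* is a finite disjoint union $N$ of complete minimal surfaces, with finitely many *nodes* $(p_k,p_k')$. These are pairs of points of $N$, all distinct. We require that:

- $p_k$ and $p_k'$ have the same image and a common unit normal $n_k$;
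- $A(p_k)\ne0$, and $p_k'$ lies on a component that is a plane;
- identifying the pairs makes $N$ connected.

If there are nodes, $\mathcal G$ is trivial. Let $\alpha^0$ and $h$ be the data of the ends of $N$.

On the conformal compactification of $N$, the operator $J$ is a multiple of a Schrödinger operator with smooth potential. Its kernel is the space $\mathcal B$ of bounded Jacobi fields. For $\beta\in\mathcal B$, let $[\beta]_k=\beta(p_k)-\beta(p_k')$, measured along $n_k$. Let $\beta(\infty)\in\mathbb R^r$ be the vector of limits at the ends, and let $\mathcal D=\{[\beta]:\beta\in\mathcal B\}$. Our first assumption is:

**(H1)** If $[\beta]=0$, then $\beta$ is the normal part of a vector in $Z$.

For $v\in E$, there is then a unique $\sigma(v)\in\mathcal D$ such that
$$\sigma(v)\cdot[\beta]=v\cdot\beta(\infty)\qquad\text{for all }\beta\in\mathcal B.\tag{7}$$
Our second assumption is:

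**(H2)** $\alpha^0\ne0$, and no component of $\sigma(P_Eh)$ vanishes.

### 4.1. Necks

Fix a node. Choose oppositely oriented conformal coordinates $\xi_1,\xi_2$, centered at $p_k,p_k'$, such that the discs $\{|\xi_i|\le4\}$ are small. In these coordinates $X=X(p_k)+\operatorname{Re}\psi_i^0(\xi_i)$, with $\psi_i^0$ holomorphic and $\psi_i^0(0)=0$. The vectors $(\psi_1^0)'(0)$, $(\psi_2^0)'(0)$, $n_k$ form a basis of $\mathbb C^3$. Define $\kappa\in\mathbb C$ by $2\kappa\,(\psi^0_1)'(0)\cdot(\psi^0_2)'(0)=1$, where the product is complex bilinear.

Let $\sigma$ be real and small. On the annulus $\{\xi_1\xi_2=\kappa\sigma^2,\ |\xi_i|\le1\}$, consider
$$X=x_*+\operatorname{Re}\psi_1(\xi_1)+\operatorname{Re}\psi_2(\xi_2)+\sigma n\log|\xi_1|.\tag{8}$$
Here $x_*,n\in\mathbb R^3$, and $\psi_i\in C^{2,1/2}$ is holomorphic with $\psi_i(0)=0$. These data are close to $X(p_k)$, $n_k$, $\psi_i^0$. The harmonic map (8) is conformal if and only if $\Xi=\xi_1\psi_1'-\xi_2\psi_2'+\sigma n$ satisfies $\Xi\cdot\Xi=0$.

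Split the Laurent series $\psi_1'\cdot\psi_2'=b_0+\xi_1b_1(\xi_1)+\xi_2b_2(\xi_2)$, and put $d_i=(-1)^{i-1}n\cdot\psi_i'-\kappa\sigma b_i$. Then
$$\Xi\cdot\Xi=\sigma^2(|n|^2-2\kappa b_0)+\sum_i\big(\xi_i^2\,\psi_i'\cdot\psi_i'+2\sigma\xi_id_i\big).$$
We therefore impose
$$|n|^2=2\kappa b_0,\qquad d_i(0)=0,\qquad\psi_i'\cdot\psi_i'+2\sigma\,\frac{d_i-d_i(0)}{\xi_i}=0.\tag{9}$$

These equations are smooth across $\sigma=0$, the last one with values in the holomorphic $C^{1,1/2}$ functions. At the base point their linearization in $(\psi_1,\psi_2)$ has a bounded right inverse. This follows from the basis property above, and from the fact that some component of $(\psi_i^0)'$ has no zero. The solutions thus form a Banach manifold on which $\sigma$ is a free parameter.

For $\sigma\ne0$ we have $|\Xi|\asymp|\xi_1|+|\xi_2|$. Hence (8) is a minimal immersion, and its Gauss map has bounded derivative in the coordinate $\log\xi_1$. After translation and division by $|\sigma|$, it converges to a catenoid as the data tend to the base point.

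On the *collars* $\{\frac12\le|\xi_i|\le1\}$, formula (8) is smooth in all parameters, apart from a term $\sigma\log|\kappa\sigma^2|\,n$ on the second collar. We replace that term by $\mu n$, with $\mu$ an independent real parameter. Call the resulting manifold of parameters $\mathcal A_k$.

**Lemma 4.1.** *The normal variations given by tangent vectors of $\mathcal A_k$ at the base point are exactly the Jacobi fields on the two punctured unit discs that are $C^{2,1/2}$ up to the boundary and have the form*
$$\dot\sigma\log|\xi_1|+\eta+o(1),\qquad-\dot\sigma\log|\xi_2|+\eta+\dot\mu+o(1).\tag{10}$$

*Proof.* The variations have this form by (8), and $\dot\sigma,\dot\mu$ are arbitrary. For the converse we may therefore assume $\dot\sigma=\dot\mu=0$, so that the given field $\varphi$ is regular.

On each disc, add a tangential field so that the resulting variation $\dot X$ satisfies $\partial X\cdot\partial\dot X=0$. This is an inhomogeneous Cauchy–Riemann equation, solved by the Cauchy transform. Since $J\varphi=0$, the field $\dot X$ is then harmonic.

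We may still add the tangential fields $\operatorname{Re}\big((a_i+a_i'\xi_i)(\psi_i^0)'\big)$. Since $A(p_k)$ is invertible and the second disc is flat, we can choose $a_1$ so that the unit normals at the two centers have the same variation $\dot n$. We choose $a_2$ so that the centers have the same variation $\dot x_*$. Finally we choose $a_1'$ to satisfy the first linearized equation of (9). The other linearized equations already hold. $\square$

### 4.2. Gluing

**Proposition 4.2.** *Let $N$ satisfy (H1) and (H2). After a translation and a dilation of $N$, there is an admissible family that converges to $N$ as $\varepsilon\to0$, locally smoothly away from the nodes and uniformly in $v$. Each node is replaced by a catenoidal neck of size comparable to $\varepsilon$.*

*Proof.* (i) *The nonlinear map.* Remove the discs $\{|\xi_i|<\frac12\}$ from $N$. Given a point of each $\mathcal A_k$, extend the displacement of the collars by a fixed bounded linear extension operator, supported near the collars. Then add a displacement $u$ along a transversal line field that is normal near the nodes and parallel to $\nu_j$ on the $j$th end.

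We take $u$ of class $C^{2,1/2}$, zero on the collars, and equal to $c\log|x|+\eta+O(|x|^{-1/2})$ on the ends, with weighted Hölder norms. Let $\mathcal X$ be the manifold of all these parameters. The mean curvature, projected to the normal line of $N$, is a smooth map $\mathcal H:\mathcal X\to\mathcal Y$. Here $\mathcal Y$ consists of the $C^{1/2}$ fields that vanish on the collars and are $O(|x|^{-5/2})$.

By Lemma 4.1, the linearization of $\mathcal H$ is $J$, acting on all fields with singularities (10) and with the above behavior at the ends. On the compactification, the logarithms correspond to point sources. By the Fredholm alternative, $J\varphi=g$ has a solution with prescribed $\dot\sigma$ and $\dot\alpha$ if and only if
$$\frac1{2\pi}\int g\beta\,d\mu+\dot\sigma\cdot[\beta]=\dot\alpha\cdot\beta(\infty)\qquad\text{for all }\beta\in\mathcal B.\tag{11}$$
The solution is unique modulo $\mathcal B$, and adding $\beta$ changes $\dot\mu$ by $-[\beta]$.

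Applying (11) to the Jacobi field $X\cdot\nu$ gives $\sigma(\alpha^0)=0$. Translations change $h$ by $\nu\cdot z$, and dilations change it to $\lambda(h-\alpha^0\log\lambda)$. We may therefore assume that $h=h^0\in E'$, keeping (H2).

(ii) *Closing the necks.* Write $\sigma=\sigma'+\sigma''$ and $\mu=\mu'+\mu''$ according to $\mathcal D\oplus\mathcal D^\perp$. We claim that $(\mathcal H,P_E\alpha,\mu',\sigma'')$ is a submersion at the base point. Indeed, (11) for translations determines the $E^\perp$ part of $\dot\alpha$. By (H1), the remaining conditions determine $\dot\sigma'$. Adding an element of $\mathcal B$ then adjusts $\dot\mu'$.

Choose a smooth section of this submersion. Along it, $\sigma'$ and $\mu''$ are smooth functions of $(g,P_E\alpha,\mu',\sigma'')$, where $g=\mathcal H$. At the base point, (i) shows that
$$\partial_\alpha\sigma'\,v=\sigma(v),\qquad\partial_{\mu'}\sigma'=0,\qquad\partial_{\sigma''}\sigma'=0,\qquad\partial_{\mu'}\mu''=0 .$$

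The collars bound true necks when $\mu_k=\sigma_k\log|\kappa_k\sigma_k^2|$ for every $k$. Put $\ell=|\log\varepsilon|$ and
$$g=\varepsilon\hat g,\qquad P_E\alpha=\alpha^0+\varepsilon v,\qquad\mu'=-2\varepsilon\ell\,\hat\mu,\qquad\sigma''=\varepsilon\hat\sigma .$$
For $v$ near $-h^0$ and for small $\hat g,\hat\sigma$, condition (H2) keeps every $\sigma_k/\varepsilon$ away from zero. The closing equations become
$$\hat\mu-\hat\sigma=\sigma(v)+(\text{a linear function of }\hat g)+o(1),$$
where $o(1)$ tends to zero in $C^1$ as $\varepsilon\to0$. Since $(\hat\mu,\hat\sigma)$ ranges over $\mathcal D\oplus\mathcal D^\perp$, the implicit function theorem gives a smooth solution with bounded first derivatives in $(v,\hat g)$.

For $\hat g=0$ we obtain $M_{\varepsilon,v}$, and $\alpha\in E$ by the flux formula. The corresponding point of $\mathcal X$ is within $O(\varepsilon\ell)$ of the base point, and its $v$-derivative is $O(\varepsilon\ell)$. Together with (8) and elliptic regularity, this gives (A1), (A2) and the stated convergence.

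(iii) *Property (A3).* For $g\in\mathcal Y$, differentiate the solution found in (ii) with respect to $\hat g$ at $0$. This solves $J\varphi=g$ with the required bounds.

We reduce $L^2$ data to this case. In conformal coordinates, the enlarged neck $\{|\xi_i|\le3\}$ lies in a cylinder $\mathbb R\times S^1$ and has length $O(\ell)$. There $J$ is a multiple of $\Delta+q$ with $q$ bounded, and we extend $q$ by zero. Let $\gamma\in\mathbb N+\frac12$. In $L^2$ with the exponential weight of rate $\gamma$, the operator $\Delta$ has an inverse of norm at most $2/\gamma$, because $|(i\xi+\gamma)^2-k^2|\ge\gamma/2$ for $\xi\in\mathbb R$ and $k\in\mathbb Z$. For a large fixed $\gamma$, we can thus invert $\Delta+q$, with a loss $e^{C\gamma\ell}=\varepsilon^{-C}$.

Solve in this way for the part of $g$ in $\{|\xi_i|\le\frac32\}$, and cut off in $\{2\le|\xi_i|\le\frac52\}$. Divide the rest of $g$ among small discs, solve on slightly larger discs, and cut off outside the support of the data. All cutoff errors lie in $\mathcal Y$ and have norm at most $\varepsilon^{-C}\|g\|_2$. $\square$

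### 4.3. Choice of the nodes

**Proposition 4.3.** *Every surface $\Sigma$ as in Theorem 7.4 belongs to a configuration that satisfies (H1) and (H2), and whose other components are a catenoid and finitely many planes.*

*Proof.* Choose $p\in\Sigma$ with $A(p)\ne0$, and let $e=\nu(p)$. If all ends of $\Sigma$ are planar, we also require that $e$ lie in the span of their limit normals. This is possible for two reasons. The span has dimension at least two, since otherwise a coordinate function would be bounded and hence constant. Also, all but finitely many directions are attained as regular values of the Gauss map.

Let $\mathcal C$ be the catenoid with waist radius $1$, axis $\mathbb Re$ and center $de$, where $d$ is large. At a normal making an angle $\phi$ with $e$, its support function is $1+\cos\phi\,(d-\log\cot\frac\phi2)$. Use the Gauss map as a coordinate on $\Sigma$ near $p$. The tangent plane of $\Sigma$ is also tangent to $\mathcal C$ when
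$$\log\cot\tfrac\phi2=d+(1-X\cdot\nu)/\cos\phi .$$
For large $d$, this defines a small analytic Jordan curve $\Gamma$ around $p$.

The disc bounded by $\Gamma$ is strictly stable. By unique continuation, no nonzero Jacobi field of $\Sigma$ vanishes on $\Gamma$. Let $\mathcal V$ be spanned by $X\cdot\nu$ and the bounded Jacobi fields of $\Sigma$, and let $n=\dim\mathcal V$. For $(p_1,\dots,p_n)$ outside a proper analytic subset of $\Gamma^n$, the points are distinct and evaluation at them is injective on $\mathcal V$. We call such tuples *good*.

For a good tuple, let $N$ consist of $\Sigma$, $\mathcal C$ and the $n$ common tangent planes. Each plane has one node with $\Sigma$ and one with $\mathcal C$. Since $\mathcal V$ contains the translation fields, $Z=\mathbb R^3$. Since $\mathcal C$ has nonzero flux, $\alpha^0\ne0$.

Bounded Jacobi fields are translation fields on $\mathcal C$ and constants on the planes. Suppose $[\beta]=0$, and subtract a translation so that $\beta=0$ on $\mathcal C$. Then $\beta$ vanishes on the planes and at each $p_i$, and hence on $\Sigma$. This proves (H1).

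Write $P_Eh=h-\nu\cdot z$, so that $z$ minimizes $|h-\nu\cdot z|$, and put $\psi=(X-z)\cdot\nu\in\mathcal V$. Write $\sigma(P_Eh)=[\beta^*]$ with $\beta^*=0$ on $\mathcal C$. Let $\sigma_i$ and $\tilde\sigma_i$ be its components at the nodes of the $i$th plane with $\Sigma$ and with $\mathcal C$. Then $\sigma_i-\tilde\sigma_i=\beta^*(p_i)$. Testing (7) with a constant on that plane gives $\sigma_i+\tilde\sigma_i=-\psi(p_i)$. Therefore
$$2\sigma_i=(\beta^*-\psi)(p_i),\qquad2\tilde\sigma_i=-(\beta^*+\psi)(p_i).$$

Suppose that all $\sigma_i$ vanish, or that all $\tilde\sigma_i$ vanish. Then $\psi=\pm\beta^*$ on $\Sigma$, so $\psi$ is bounded and all ends of $\Sigma$ are planar. Test (7) with the field equal to $\psi$ on $\Sigma$ and to zero elsewhere. This gives
$$\sum_{\text{ends of }\Sigma}(h_j-\nu_j\cdot z)^2=\sum_i\sigma_i\psi(p_i)\le0 .$$
By the choice of $e$, the number $e\cdot z$ is then bounded independently of $d$. The ends of $\mathcal C$ have heights $d\pm\log2$, so $|h-\nu\cdot z|^2\ge2d^2-O(d)$. All other heights are bounded, so the competitor $z=tde$ gives at most $(2(1-t)^2+rt^2)d^2+O(d)$. For small $t>0$ and large $d$, this contradicts the minimality of $z$.

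Finally, $\sigma_i$ and $\tilde\sigma_i$ are quotients of analytic functions on the connected manifold $\Gamma^n$, and they are permuted when the points are permuted. If one $\sigma_i$ vanished identically, all would, and likewise for $\tilde\sigma_i$. We have excluded this, so (H2) holds for a generic good tuple. $\square$

## 5. Evolution equations

In this section, we fix an admissible family, choose the initial surfaces, and derive the equations satisfied by the sheets.

Time runs over $[t_0,0)$, with $|t_0|$ sufficiently small. Put
$$s=|t|^{1/4},\quad\tau=-\log|t|,\quad\Lambda=\tau^{-4/3},\quad\lambda_*=\Lambda|t|,$$
$$L=\tfrac34\tau,\quad\varepsilon=\tfrac4{3L},\quad R=s^2,\quad\vartheta=s\tau^{-1/4}.$$
We write $s_0,\tau_0,\lambda_0$ for the values of $s,\tau,\lambda_*$ at $t_0$. Every positive power of $s$ is much smaller than every power of $1/\tau$. All constants are independent of $t_0$, and of the parameters $q,t_1$ below.

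For $m=(\lambda,v,z)$, let $M_m=\lambda M_{\varepsilon,v}+z$, and let $M_m^\rho$ be the image of $M_{\varepsilon,v}^{\rho/\lambda}$. We use parameters satisfying
$$\tfrac12<\lambda/\lambda_*<2,\qquad|v+h^0|<\delta,\qquad z\in Z,\quad|z|<\lambda_* .\tag{12}$$
The ends of $M_m$ are the graphs of
$$u^m=\lambda\alpha\log(|x|/\lambda)+\lambda h+\nu\cdot z+O(\lambda^{3/2}|x|^{-1/2}).$$
Replace $u^m$ by $\chi u^m$, and close each end at $|x|=3$ with a fixed smooth disc of revolution lying outside $B_3$. This gives a closed surface $F_m$. Let
$$\varrho=|X|+s^4,\qquad\omega=c_0\big(s^{9/2}+s^{5/2}|X|+|X|^{7/2}\big),$$
where $c_0$ is a small constant depending on the closing discs.

**Definition 5.1.** A surface is *trapped* at time $t$ if, for some $m$ satisfying (12), it is the normal graph over $F_m$ of a field $w$ with $|\nabla^kw|<\omega\varrho^{-k}$ for $k=0,1,2$.

This is an open condition. The sheets of a trapped surface, labelled by their closing discs, form a graph $u:\{s^3\le|x|\le2\}\to\mathbb R^r$. We put
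$$\theta=1-\chi_R,\qquad\tilde u=\theta\chi u,\qquad U(x,t)=|t|+|x|^4/64,$$
and note that $U_t+\Delta^2U=0$.

### 5.1. Initial surfaces

Let $\mathcal Q$ be the space of $\mathbb R^r$-valued polynomials $q$ of degree at most four with $\Delta^2q\perp\alpha^0$. Our parameter domain is
$$\Omega=\{q\in\mathcal Q:\ |q|<\tau_0^{1/40},\ |q^\perp|<\tau_0^{-1/4}\}.$$
The derivatives of $G(\cdot,1)$ are linearly independent on every open set. We can therefore choose $\phi_q\in C_c^\infty(\{1<|x|<2\})$, linear in $q$, such that $G(\cdot,1)*\phi_q$ has fourth Taylor polynomial $q$ at $0$.

Let $m_0=(\lambda_0,-h^0,0)$, and define $y_0$ by $y_0|t_0|=\lambda_0(\alpha\log(s_0/\lambda_0)+h)$. Modify the sheets of $F_{m_0}$ to
$$u=\chi\Big[y_0|t_0|+\theta y_0\frac{|x|^4}{64}+\chi_{s_0}\big(u^{m_0}-y_0|t_0|\big)+\lambda_0\phi_q(x/s_0)\Big].\tag{13}$$
This changes nothing for $|x|\le s_0^2$. Elsewhere the change is $o(1)|x|^4$ as $t_0\to0$, with the corresponding bounds on derivatives. Hence the surface is trapped for every $q\in\Omega$.

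Let $f_q$ be its Willmore flow, starting at time $t_0$. Until Proposition 7.3, we assume that $f_q$ exists and is trapped on an interval $[t_0,t_1]$ with $t_1<0$.

### 5.2. The sheets

**Lemma 5.2.** *We have $|\nabla^kA|\lesssim|X|^{-k-1}$ where $|X|\ge s^3/2$, and $|\nabla^kA|\lesssim\tau^C\varrho^{-k-1}$ elsewhere. With $d=s^4/|x|+(s+|x|)^{5/2}$, the sheets satisfy $|u|\lesssim|x|d$ and*
$$|H-\Delta u|+|x|\,|\nabla(H-\Delta u)|+|x|^2|u_t+\Delta^2u|\lesssim d^{2.9}/|x| .\tag{14}$$

*Proof.* Apply Theorem 3.3 on a ball whose radius is a small multiple of $|X|$ in the first case, and $\tau^{-C}\varrho$ in the second. Trapping, (A1) and (A2) make the energy in this ball small during the required time interval. If that interval reaches $t_0$, use the derivative bounds of the initial surface.

The bound on $u$ follows from trapping and $|u^m|\lesssim s^4$. The quantities in (14) are of cubic order in the derivatives of $u$, so (14) follows from (4). $\square$

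It follows that on all of $\mathbb R^2$,
$$\tilde u_t+\Delta^2\tilde u=\mathcal S:=\Delta\big([\Delta,\theta]u\big)+[\Delta,\theta]\Delta u+F .$$
The term $F$ consists of $\theta\chi(u_t+\Delta^2u)$, $\theta_tu$ and commutators with $\chi$. It is supported in $\{R\le|x|\le2\}$, and
$$|F|\lesssim s^{11/2}|x|^{-3}\ \ (|x|\le s),\qquad|F|\lesssim|x|^4\ \ (|x|\ge s),\qquad\int_{|x|\le s}|F|\lesssim s^{7/2}.\tag{15}$$

Define
$$a=-\frac1{2\pi}\int u\,\Delta\theta\,dx,\qquad c=-\frac1{2\pi}\int\Delta u\,\Delta\theta\,dx .$$
The functional used here takes the value $1$ on $\log|x|$ and $0$ on constants. Trapping therefore gives
$$a=\lambda\alpha+O(s^{9/2}),\qquad|a|\lesssim\lambda_*,\qquad|a^\perp|\lesssim\lambda_*/\tau .\tag{16}$$
For a test function $\varphi$, integration by parts gives
$$\langle\mathcal S,\varphi\rangle=2\pi a\,\Delta\varphi(0)+2\pi c\,\varphi(0)+\int F\varphi+O\Big(s^6\sup_{B_{2R}}|\nabla^3\varphi|+R\sup_{B_{2R}\setminus B_R}|\Delta u|\,\sup_{B_{2R}}|\nabla\varphi|\Big).\tag{17}$$

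Let $P(t)$ be the fourth Taylor polynomial at $0$ of $G(\cdot,|t|)*\tilde u(t)$. Define $y$, $P^\circ$ and $Y$ by
$$y=\Delta^2P,\qquad P=y|x|^4/64+P^\circ,\qquad\tilde u=yU+Y .$$
Then $dP/dt$ is the fourth Taylor polynomial of $G(\cdot,|t|)*\mathcal S(t)$. With $Y_0=\tilde u(t_0)-y_0U(t_0)$, Duhamel's formula reads
$$Y-P^\circ=\int\widetilde G(x,t;\xi,t_0)Y_0(\xi)\,d\xi+\int_{t_0}^t\big\langle\mathcal S(t'),\widetilde G(x,t;\cdot,t')\big\rangle\,dt' .\tag{18}$$

The unstable modes are recorded by
$$\Phi(q,t)=P^\circ+\big(y^\perp+\tfrac13\Lambda h^0\big)|x|^4/64\ \in\mathcal Q .$$
By (13), (A1) and $\varepsilon L=\frac43$, there is $q_0\in\mathcal Q$ such that
$$\Phi(q,t_0)=\lambda_0\,(q+q_0)(x/s_0),\qquad|q_0|\lesssim1,\qquad|q_0^\perp|\lesssim\tau_0^{-1}\log\tau_0.\tag{19}$$

## 6. Energy estimates

In this section, we estimate $H$ and $Y$. From now until Proposition 7.3, we also assume that
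$$\Phi(q,t_1)=0.\tag{20}$$
The inner region is controlled by the quantity
$$D(t)=\lambda_*\vartheta^{-2}+\sup_{B_{4\vartheta}\setminus B_{\vartheta/2}}|H|+\vartheta\|V\|_{L^2(B_{2\vartheta})}.$$

**Lemma 6.1.** *We have $\sup_{B_{4\vartheta}}|H|\lesssim\tau^CD$, $\ |c|\lesssim D/\tau$ and $\|H\|_{L^2(B_{4\vartheta})}\lesssim\vartheta D$. On the circle $|x|=\rho_1:=s^{9/5}$,*
$$P_E\Delta u=c\log(\rho_1/\lambda)+O\big(|c|\log\tau+s^{1/3}D\big).\tag{21}$$

*Proof.* Pull $H$ back to $M_m$. On $B_{4\vartheta}$ we have $\omega/\varrho\lesssim s^{1/2}$, so (1) gives
$$|JH+V|\lesssim\tau^Cs^{1/2}\big(|\nabla^2H|+\varrho^{-1}|\nabla H|+\varrho^{-2}|H|\big).$$
Apply interior $W^{2,2}$ estimates to $\Delta H+|A^0|^2H=-V$ on balls of radius $\tau^{-C}\varrho$. They give
$$\|\varrho(JH+V)\|_{L^2(M_m^\vartheta)}\lesssim\tau^Cs^{1/2}\Big(\sup_{B_{2\vartheta}}|H|+D\Big).$$
The first claim follows from Lemma 3.2 by absorption.

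On $\{s^3\le|x|\le\vartheta\}$ the slope of the sheets is $O(s)$. The same interior estimates show that the flat Laplacian satisfies $\Delta H=-V+g_2$, with $\||x|g_2\|_2\lesssim\tau^CsD$. By Lemma 3.1, for some $c_1,\eta_1\in\mathbb R^r$,
$$H=c_1\log|x|+\eta_1+O(\tau^Cs^{4/5}D)\qquad\text{for }R\le|x|\le\rho_1 .$$
By (14), the same expansion holds for $\Delta u$. Hence $c=c_1+O(\tau^Cs^{4/5}D)$.

Choose a field $\varphi_{c_2,z_2}$ on $M_m$ whose leading part agrees with this expansion at $|x|=4R$. Lemma 3.2 on $M_m^{4R}$ gives $|H-\varphi_{c_2,z_2}|\lesssim\tau^Cs^{1/2}D$. Comparing with (3) on $\{R\le|x|\le3R\}$ yields $|c-c_2|\lesssim\tau^Cs^{1/2}D$, and then (21). In particular, $|c-P_Ec|\lesssim\tau^Cs^{1/2}D$.

Next we have
$$\Delta(\theta\Delta u)=[\Delta,\theta]\Delta u-\theta u_t+\theta(u_t+\Delta^2u).\tag{22}$$
Represent $\theta\Delta u$ by the Green's function of the disc of radius $\vartheta$, at a point with $|x|\ge\rho_1$. The first term of (22) contributes $c\log(|x|/\vartheta)+O(\tau^CDR/|x|)$. The boundary values and the other two terms contribute $O(D)$. Thus
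$$\Delta u=c\log(|x|/\vartheta)+O(D)\qquad\text{for }\rho_1\le|x|\le\vartheta .$$
Comparing with (21) gives $|c|\log(\vartheta/\lambda)\lesssim D+|c|\log\tau$, so $|c|\lesssim D/\tau$. The $L^2$ bound follows, using the first claim inside radius $\rho_1$. $\square$

**Convention.** For a function $g$ of time, let
$$\langle g\rangle(t)=\Big(\vartheta^{-4}\int_{\max(t_0,\,t-\vartheta^4)}^t|g|^2\,dt'\Big)^{1/2}.$$
We write $g=O^*(b)$ if $\langle g\rangle\lesssim b$. The bounds and weights below vary slowly on intervals of length $\vartheta^4$, so such terms can be integrated like terms of size $O(b)$. Put
$$K=1+\sup_{[t_0,t_1]}\frac{\vartheta^2\langle D\rangle}{\tau^{1/20}\lambda_*}<\infty .$$
By Lemma 6.1,
$$c=O^*\big(K\tau^{-9/20}\lambda_*s^{-2}\big).\tag{23}$$

**Lemma 6.2.** *Let $b=\tau^{1/40}+K\tau^{-9/20}$ and $b_\perp=\tau_0^{-1/4}(s/s_0)^{1/2}+K\tau^{-9/20}$.*

*(i) We have*
$$\frac{dy}{d\tau}=-\frac a{4|t|}+\frac{\kappa_0c}{s^2}+O^*(Ks^{1/2}).\tag{24}$$
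*The coefficients of degree $k$ of $P^\circ$ are $O\big((1+K\tau^{-9/20})\lambda_*s^{-k}\big)$. Those of $(P^\circ)^\perp$ are $O(K\tau^{-9/20}\lambda_*s^{-k})$.*

*(ii) For $s^{5/3}\le|x|\le s$ and $k\le3$,*
$$|\nabla^kY|\lesssim b\,\lambda_*|x|^{-k}\log(2s/|x|).$$
*The same holds for $Y^\perp$ with $b_\perp$ in place of $b$.*

*(iii) For $s\le|x|\le\frac12$, we have $|Y|\lesssim K|x|^4$.*

*Proof.* (i) Insert the $k$th derivatives of $G(\cdot,|t|)$ into (17). The two main terms are $O(s^{-4-k}|a|+s^{-2-k}|c|)$. By (15) and Lemma 6.1, the others are $O^*(Ks^{1/2-k})$. With (5), this gives (24).

The main terms are Taylor coefficients of radial functions, so they do not contribute to the quartic part of $P^\circ$. Integrating backwards from $P^\circ(t_1)=0$, and using (16) and (23), gives the bounds on the coefficients.

(ii) By (i), it remains to estimate the right side of (18). Let $\rho=|x|+s$ and $s'=|t'|^{1/4}$. We divide the terms into four groups.

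*The part of $F$ with $|\xi|\ge s'$.* Use (6) where $\rho'\ge4\rho$. Elsewhere estimate $G$ and its Taylor terms separately by (5). Since $|F|\lesssim(\rho')^4$, and $\{\rho'\le\bar\rho\}$ has space-time measure $O(\bar\rho^{\,6})$, the contribution is $O(\rho^{5-k})$.

*The other sources, for $s'\ge4\rho$.* By (6) and (17), they contribute at most a constant times
$$\rho^{5-k}\int\big(|a|(s')^{-9}+|c|(s')^{-7}+K(s')^{-9/2}\big)\,dt' .$$
By (16) and (23), this integral is dominated by the times with $s'$ comparable to $\rho$. It obeys the claimed bounds.

*The other sources, for $s'\le4\rho$.* The Taylor terms are estimated as in (i). For $G$ itself, put $\varsigma=t-t'$. The term with $a$ is bounded by
$$\sup|a|\int_0^{Cs^4}(|x|+\varsigma^{1/4})^{-4-k}\,d\varsigma\lesssim\sup|a|\,|x|^{-k}\log(2s/|x|).$$
For the term with $c$, apply Cauchy–Schwarz on intervals of length $\vartheta^4$. This gives the same bound with $s^2\sup\langle c\rangle$ in place of $\sup|a|$.

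The first error in (17) contributes $O(s^6|x|^{-1-k})=O(s^{13/3}|x|^{-k})$. The second is smaller, by a factor $\tau^CR/|x|$, than the bound just obtained from (23). Finally, the time integral of $|\nabla^kG|$ is $O(s^{3-k}|x-\xi|^{-1})$. By (15), the rest of $F$ therefore contributes $O(s^{13/2-k}|x|^{-1})=O(s^{9/2-k})$.

*The initial term.* By (13), for $2s_0^2\le|\xi|\le2s_0$ we have
$$|\nabla^kY_0|\lesssim\tau_0^{1/40}\lambda_0|\xi|^{-k}\log(4s_0/|\xi|),$$
and the same holds for $Y_0^\perp$ with $\tau_0^{-1/4}$ in place of $\tau_0^{1/40}$. Moreover, $Y_0$ is $O(s_0^4)$ for $|\xi|\le2s_0^2$, zero for $2s_0\le|\xi|\le1$, and $O(|\xi|^4)$ for $|\xi|\ge1$.

The last region contributes $O(\rho^{5-k})$, by the rapid decay of $G$. For the other regions, suppose first that $s_0\ge4\rho$. Then use (6) and $\lambda_0(s/s_0)^5\lesssim\lambda_*(s/s_0)^{1/2}$. If $s_0\le4\rho$, put the derivatives on $Y_0$ near $\xi=x$, and on the kernel elsewhere. In both cases we obtain the claimed bounds.

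(iii) Use the same division, now with $\rho\le2|x|$. Each group contributes $O(K|x|^4)$. The only integrals not dominated by $s'\asymp\rho$ come from the quartic Taylor terms. They are at most $CK|x|^4\int_{\tau_0}^\infty\Lambda\,d\tau\lesssim K|x|^4$. $\square$

**Proposition 6.3.** *We have $K\lesssim1$ and $\|H\|_{L^2(B_{2\vartheta})}\lesssim\tau^{1/20}\lambda_*/\vartheta$. Moreover, $|u|\lesssim(s+|x|)^4$ for $s^3\le|x|\le\frac12$.*

*Proof.* For $s^3\le|x|\le s^{5/3}$, trapping gives $|u|\lesssim\tau\lambda_*$. Lemma 6.2(ii) at $|x|=s^{5/3}$ then gives $|y|\lesssim b\tau\Lambda$. Since $\tau\Lambda\vartheta^2=\lambda_*\vartheta^{-2}$, the same lemma and (14) yield
$$|H|+\vartheta|\nabla H|\lesssim\beta:=b\,\lambda_*\vartheta^{-2}\log\tau\qquad\text{on }B_{4\vartheta}\setminus B_{\vartheta/2}.$$

Let $\gamma=\chi_{2\vartheta}(X)^4$ and $\mathcal E=\int\gamma|H|^2d\mu$. From $\partial_tH=\Delta V+|A|^2V$ and $\partial_t\,d\mu=-HV\,d\mu$, we obtain
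$$\frac{d\mathcal E}{dt}=-2\int\gamma V^2d\mu+2\int V\,(2\nabla\gamma\cdot\nabla H+H\Delta\gamma)\,d\mu+\int H^2\partial_t\gamma\,d\mu .$$
The last two integrands are supported in the annulus above, where $|A|\lesssim\vartheta^{-1}$. Young's inequality and Lemma 6.1 give
$$\frac{d\mathcal E}{dt}+\int\gamma V^2d\mu\lesssim\vartheta^{-2}\beta^2,\qquad\mathcal E\lesssim\vartheta^2D^2\lesssim\vartheta^2\beta^2+\vartheta^4\int\gamma V^2d\mu .$$

At time $t_0$, (13) gives $|H|\lesssim|y_0||X|^2$ on the support of $\gamma$, so $\mathcal E\lesssim\vartheta^2\beta^2$. By Gronwall's lemma this bound persists. Integrating over an interval of length $\vartheta^4$ then gives $\langle D\rangle\lesssim\beta$. Hence
$$K\lesssim1+K\sup_{\tau\ge\tau_0}\tau^{-1/2}\log\tau,$$
and $K\lesssim1$ when $|t_0|$ is small. The other claims follow from the bounds on $\mathcal E$, $y$ and $Y$. $\square$

## 7. A priori estimates and singularity models

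In this section, we show that a trapped flow satisfying (20) stays away from the boundary of every condition imposed on it. The main theorems then follow from a degree argument. Here $o(1)$ denotes a quantity that tends to zero as $t_0\to0$, uniformly in $q$, $t$ and $t_1$.

**Proposition 7.1.** *The parameters in Definition 5.1 satisfy $\lambda/\lambda_*=1+o(1)$, $v=-h^0+o(1)$ and $z=o(\lambda_*)$. Moreover, $|q|\lesssim1$ and $|q^\perp|\lesssim\tau_0^{-2/5}$.*

*Proof.* Put $e=\tau_0^{-2/5}+\tau_0^{-1/4}(s/s_0)^{1/2}\log\tau$, so that $e=o(1)$. A bar denotes the mean over a circle.

(i) *The heights.* Let $\rho=s/\tau$, and integrate $\Delta\tilde u=[\Delta,\theta]u+\theta\Delta u$ radially. By (14) and Proposition 6.3,
$$\bar u(\rho)=\bar u(2R)+a\log(\rho/2R)+O(\tau^{-7/10}\lambda_*).$$
Trapping gives $\bar u(2R)=\bar u^m(2R)+O(s^{9/2})$. We compare this with $u=yU+Y$, using (16), (A1), Lemma 6.2(ii) and $\log(\rho/\lambda)=L+O(\log\tau)$. The result is
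$$y^0|t|=\lambda L+O(\tau^{1/20}\lambda_*),\qquad y^\perp|t|=\lambda\big(\tfrac43v+h^0\big)+\nu\cdot z+O(e\lambda_*).\tag{25}$$

(ii) *The scale.* By (16), (23), (24) and (25),
$$\frac{dy^0}{d\tau}=-\frac{y^0}{3\tau}+O^*(\tau^{-9/20}\Lambda),\qquad\text{so}\qquad\frac d{d\tau}\big(\tau^{1/3}y^0\big)=O^*(\tau^{-29/20}).\tag{26}$$
By (13), initially $\tau^{1/3}y^0=\frac34+O(\tau_0^{-1}\log\tau_0)$. With (25), this gives $\lambda/\lambda_*=1+O(\tau_0^{-9/20})$.

(iii) *The source $c^\perp$.* The bound (23) is too weak for the equation of $y^\perp$. We show that $c^\perp$ is smaller up to a time derivative.

Let $\Psi=\log_+\big(s/\max(|x|,\rho_1)\big)$. Every smooth function $\varphi$ satisfies $\bar\varphi(s)-\bar\varphi(\rho_1)=\frac1{2\pi}\int\Psi\Delta\varphi$. Apply this to (22), and use (15) and (21):
$$Lc=P_E\Big[\overline{\Delta u}(s)+\frac1{2\pi}\int\Psi\,\tilde u_t\Big]+O^*(e\lambda_*s^{-2}).$$

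Insert $\tilde u=yU+Y$. We have $\overline{\Delta U}(s)=s^2/4$ and $\frac1{2\pi}\int\Psi U_t=-s^2/4+O(\rho_1^2)$, so the terms containing $y$ cancel up to a negligible error. Now take the $\perp$ component. By (24) and Lemma 6.2(ii), the three terms
$$\frac{dy^\perp}{dt}\int\Psi U,\qquad\overline{\Delta Y^\perp}(s),\qquad\int\Psi_tY^\perp$$
are $O^*(e\lambda_*s^{-2})$. Here the region $|x|\le s^{5/3}$, where $|Y|\lesssim s^4$, is negligible. Therefore
$$Lc^\perp=\frac{dI}{dt}+O^*(e\lambda_*s^{-2}),\qquad I=\frac1{2\pi}P_E\int\Psi Y^\perp=O(e\lambda_*s^2).$$

(iv) *The shape.* Define
$$k=\Lambda^{-1}\Big(y^\perp-\frac{\kappa_0I}{Ls^6}\Big)=\Lambda^{-1}y^\perp+O(e/\tau).$$
By (16), (24), (25) and the last two steps,
$$\tau\frac{dk}{d\tau}=\frac43k-\frac49v+O^*(e),\qquad k=\frac43v+h^0+\frac{\nu\cdot z}{\lambda_*}+O(e).\tag{27}$$
Write $k+\frac13h^0=k_1+k_2$ with $k_1\in E'$ and $k_2\in E^\perp$. Eliminating $v$ gives
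$$\tau\frac{dk_1}{d\tau}=k_1+O^*(e),\qquad\tau\frac{dk_2}{d\tau}=\frac43k_2+O^*(e).$$

By (20), both $k_1$ and $k_2$ are $O(e/\tau)$ at time $t_1$. Integrating backwards,
$$|k_1|+|k_2|\lesssim\tau_0^{-1}+\tau\int_\tau^\infty\frac{e(\tau')}{(\tau')^2}\,d\tau'\lesssim\tau_0^{-2/5}.$$
The second relation in (27) now gives the claims for $v$ and $z$. At time $t_0$, this estimate and Lemma 6.2(i) bound $\Phi(q,t_0)$. By (19), they give the claims for $q$. $\square$

**Proposition 7.2.** *At each $t\in[t_0,t_1]$, the surface is the normal graph of a field $w'$ over some $F_{m'}$, where $m'$ satisfies the conclusions of Proposition 7.1 and $|\nabla^kw'|\le\frac12\omega\varrho^{-k}$ for $k=0,1,2$.*

*Proof.* Apply Lemma 3.1 to $u$ on $\{s^3\le|x|\le\vartheta\}$, with $g_1=H$ and $g_2=\Delta u-H$. By (14) and Proposition 6.3, there are $a_1,\eta_1\in\mathbb R^r$ such that
$$|u-a_1\log|x|-\eta_1|\lesssim\tau^Cs^3|x|\qquad\text{for }R\le|x|\le\vartheta/2.\tag{28}$$
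Hence $w$ is constant up to $O(\tau^Cs^5)$ on each boundary circle of $M_m^{4R}$.

Expanding the mean curvature of a normal graph gives $Jw=H+O(\tau^C\omega^2\varrho^{-3})$. Thus $\|\varrho Jw\|_{L^2(M_m^{4R})}\lesssim\tau^Cs^5$. By Lemma 3.2, there is a field $\varphi$ of the form (3), of size $O(\tau^Cs^{9/2})$, with $|w-\varphi|\lesssim\tau^Cs^5$ on $M_m^{4R}$.

The field $\varphi$ is the derivative of $M_m$ in a direction $\dot m$ of relative size $O(\tau^Cs^{1/2})$. Put $m'=m+\dot m$. By (A2), the new graph function satisfies
$$w'=w-\varphi+O(\tau^Cs^5)=O(\tau^Cs^5)\qquad\text{on }M_{m'}^{3R}.$$
In particular, $a_1$ and $\eta_1$ agree with the coefficients of $u^{m'}$ up to $O(\tau^Cs^5)$. Using (28) and Proposition 6.3 again, we get
$$|w'|\lesssim\tau^Cs^3(s^2+|X|)\lesssim\tau^Cs^{1/2}\omega\quad(|X|\le2s),\qquad|w'|\lesssim|X|^4\quad(s\le|X|\le\tfrac13).$$

Lemma 5.2 and (4) now prove the claim on $B_{\rho_*}$, for a small fixed $\rho_*$. Outside $B_{\rho_*}$, all derivatives of the curvature are bounded and the elapsed time is at most $|t_0|$. There both the surface and $F_{m'}$ are $o(1)$-close in $C^2$ to the initial surface. $\square$

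**Proposition 7.3.** *For every admissible family and all small $|t_0|$, some flow $f_q$ exists and is trapped on $[t_0,0)$. Its parameters can be chosen so that $\lambda/\lambda_*$ has a positive limit as $t\to0$.*

*Proof.* Let $\mathcal O\subset\Omega\times[t_0,0)$ be the set of pairs $(q,t_1)$ such that $f_q$ exists and is trapped on $[t_0,t_1]$. By short time existence and continuous dependence, $\mathcal O$ is relatively open and $\Phi$ is continuous on it. Its slice at $t_0$ is $\Omega$. By (19), $\Phi(\cdot,t_0)$ is an affine isomorphism with its zero in $\Omega$, so its degree is nonzero.

Fix $t_2<0$. We claim that the zeros of $\Phi$ in $\mathcal O\cap\{t_1\le t_2\}$ form a compact set. By Proposition 7.1, their parameters $q$ lie in a compact subset of $\Omega$. By Lemma 5.2, a limit of such flows is smooth up to and including the limiting time. By Propositions 7.1 and 7.2, it is still trapped. This proves the claim.

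Homotopy invariance of the Brouwer degree, for varying domains, now shows that $\Phi(\cdot,t_1)$ has a zero in $\mathcal O$ for every $t_1<0$. Let $t_1\to0$, and take a convergent subsequence of these zeros. The same estimates show that the limit flow exists and is trapped on $[t_0,0)$.

The first relation in (25) and the integrated form of (26) pass to the limit. Since $\tau^{-29/20}$ is integrable, $\lambda/\lambda_*$ converges. $\square$

**Theorem 7.4.** *For every complete, connected, non-flat minimal surface $\Sigma$ with finite total curvature and embedded ends, there is a Willmore flow of a closed connected surface with $T<\infty$ and a single singular point, such that (2) converges to the union of $\Sigma$, a catenoid and finitely many planes, in the sense stated in Section 1.*

*Proof.* Propositions 4.3 and 4.2 provide a configuration $N$ and an admissible family. Let $f$ be the flow given by Proposition 7.3. By Lemma 5.2, its curvature stays bounded away from the origin.

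On compact sets, $(f-z)/\lambda$ is a normal graph over $M_{\varepsilon,v}$ of size $O(\tau^Cs^{1/2})$. By Lemma 5.2 and (4), this graph tends to zero with all derivatives, faster than any power of $\varepsilon$. The rescaled flow therefore has the same limit and the same necks as $M_{\varepsilon,v}$, and these are described by Proposition 4.2.

It remains to shift time, and to absorb into $x(t)$ and $c_*$ both the normalization of $N$ and the limit of $\lambda/\lambda_*$. $\square$

**Theorem 7.5.** *Assume in addition that $\Sigma$ has a catenoidal end, and that every bounded $\mathcal G$-invariant Jacobi field is the normal part of a vector in $Z$. Then there is such a flow on the compactification of $\Sigma$ for which (2) converges locally smoothly to $\Sigma$.*

*Proof.* Take $N=\Sigma$ with no nodes. The hypotheses are exactly (H1) and (H2), and $F_m$ is diffeomorphic to the compactification of $\Sigma$. The flow preserves $\mathcal G$-invariance by uniqueness. The preceding proof therefore applies, and there are no necks. $\square$

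**Corollary 7.6.** *Theorem 7.5 applies to every Costa–Hoffman–Meeks surface and every Jorge–Meeks $k$-noid.*

*Proof.* The bounded Jacobi fields of a Costa–Hoffman–Meeks surface form a four-dimensional space, generated by the translations and the rotation about the vertical axis [Na, Mo]. Let $\mathcal G$ be generated by the reflections in its vertical symmetry planes. Only the vertical translation is invariant, and it lies in $Z$.

The Jorge–Meeks $k$-noid, $k\ge3$, has Gauss map $\zeta\mapsto\zeta^{k-1}$. Separation of variables shows that its bounded Jacobi fields are the three translation fields. Its limit normals span a plane of symmetry, and we let $\mathcal G$ be generated by the reflection in that plane. $\square$

## References

[BHK] J. B. van den Berg, J. Hulshof, J. R. King. Formal asymptotics of bubbling in the harmonic map heat flow. *SIAM J. Appl. Math.* 63 (2003).

[BK] J. Bricmont, A. Kupiainen. Universality in blow-up for nonlinear heat equations. *Nonlinearity* 7 (1994).

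[Bl] S. Blatt. A singular example for the Willmore flow. *Analysis* 29 (2009).

[BN] R. Buzano, H. T. Nguyen. Singularities in mean curvature flow of immersed surfaces. arXiv:2612.28756.

[CFS] R. Chill, E. Fašangová, R. Schätzle. Willmore blowups are never compact. *Duke Math. J.* 147 (2009).

[DMSS] A. Dall'Acqua, M. Müller, R. Schätzle, A. Spener. The Willmore flow of tori of revolution. arXiv:2005.13500.

[DPW] J. Dávila, M. del Pino, J. Wei. Singularity formation for the two-dimensional harmonic map flow into $S^2$. *Invent. Math.* 219 (2020).

[KS1] E. Kuwert, R. Schätzle. The Willmore flow with small initial energy. *J. Differential Geom.* 57 (2001).

[KS2] E. Kuwert, R. Schätzle. Gradient flow for the Willmore functional. *Comm. Anal. Geom.* 10 (2002).

[KS3] E. Kuwert, R. Schätzle. Removability of point singularities of Willmore surfaces. *Ann. of Math.* 160 (2004).

[Li] L.-S. Li. Willmore flow of complete surfaces. arXiv:2212.08692.

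[LN] T. Lamm, H. T. Nguyen. Branched Willmore spheres. *J. Reine Angew. Math.* 701 (2015).

[LZ] T.-K. Lee, X. Zhao. Closed mean curvature flows with asymptotically conical singularities. Preprint, 2024.

[MBS] E. Mäder-Baumdicker, J. Seidel. The Willmore energy landscape of spheres and avoidable singularities of the Willmore flow. arXiv:2506.23359.

[Mo] F. Morabito. Index and nullity of the Gauss map of the Costa–Hoffman–Meeks surfaces. *Indiana Univ. Math. J.* 58 (2009).

[MS] U. F. Mayer, G. Simonett. A numerical scheme for axisymmetric solutions of curvature-driven free boundary problems, with applications to the Willmore flow. *Interfaces Free Bound.* 4 (2002).

[MZ] F. Merle, H. Zaag. Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$. *Duke Math. J.* 86 (1997).

[Na] S. Nayatani. Morse index and Gauss maps of complete minimal surfaces in Euclidean 3-space. *Comment. Math. Helv.* 68 (1993).

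[PR] J. Pérez, A. Ros. The space of properly embedded minimal surfaces with finite total curvature. *Indiana Univ. Math. J.* 45 (1996).

[RS] P. Raphaël, R. Schweyer. Stable blowup dynamics for the 1-corotational energy critical harmonic heat flow. *Comm. Pure Appl. Math.* 66 (2013).

[Sc] R. Schoen. Uniqueness, symmetry, and embeddedness of minimal surfaces. *J. Differential Geom.* 18 (1983).

[St] M. Stolarski. Closed Ricci flows with singularities modeled on asymptotically conical shrinkers. Preprint, 2022.

[Tr] M. Traizet. An embedded minimal surface with no symmetries. *J. Differential Geom.* 60 (2002).

[Ya] S.-D. Yang. A connected sum construction for complete minimal surfaces of finite total curvature. *Comm. Anal. Geom.* 9 (2001).
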